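\documentclass[11pt]{amsart}
\usepackage{amssymb, amsmath, amsfonts, amsthm}

\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\wcK}{\widehat{\cK}}
\newcommand{\bc}{\boldsymbol{c}}
\newcommand{\be}{\boldsymbol{e}}
\newcommand{\bff}{\boldsymbol{f}}
\newcommand{\bp}{\boldsymbol{p}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\numberwithin{equation}{section}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Prime values of inseparable quadratic polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

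\begin{document}

\begin{abstract}
We prove the Bateman--Horn asymptotic formula, with a power saving, for every irreducible inseparable quadratic polynomial over $\FF_q[T]$. Such polynomials exist only when $q$ is even, and we need no other condition on $q$. For instance, the number of $G \in \FF_2[T]$ of degree $n$ for which $G^2+T$ is irreducible is asymptotic to $2^n/(2n)$.
\end{abstract}

\maketitle

\section{Introduction}

This paper settles a form of Landau's problem about primes $n^2+1$, in which the integers are replaced by polynomials over a finite field of characteristic two. The smallest case needs almost no notation. In $\FF_2[T]$, the polynomial $G^2+1$ is always a square, so we ask instead how often $G^2+T$ is irreducible. The first irreducible values are
\[ \begin{array}{lcl}
(T+1)^2+T &=& T^2+T+1 \\
(T^2+1)^2+T &=& T^4+T+1 \\
(T^3+1)^2+T &=& T^6+T+1 \\
(T^3+T^2+T+1)^2+T &=& T^6+T^4+T^2+T+1 .
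\end{array} \]
There are none with $\deg G=4$, and there are twelve with $\deg G=7$; see~\cite{Thakur}. If $G^2+T$ behaves like a random polynomial of its degree, then about $2^n/(2n)$ of the $G$ of degree $n$ should give irreducible values. We will prove that they do.

Some notation is needed for the general statements. As a rule, capital letters stand for polynomials or Laurent series in $T$, calligraphic letters for sets and rings, and bold letters for polynomials in other variables.

Let $q$ be any power of $2$. Put $\cR=\FF_q[T]$, $\cK=\FF_q(T)$ and $\wcK=\FF_q((T^{-1}))$. For $Z \in \wcK$, write $|Z|=q^{\deg Z}$ and $Z'=dZ/dT$. A \emph{prime} is a monic irreducible element of $\cR$, and $\cM_n$ is the set of monic polynomials of degree $n$. The M\"obius function is $\mu$. The von Mangoldt function $\Lambda$ equals $\deg P$ on the positive powers of a prime $P$, and $0$ on other monic polynomials. Throughout, $n$ is large and
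\[ \delta = 10^{-10}. \]
Implied constants may depend on $q$, on the quadratic under discussion, and on $\varepsilon$ where it appears.

\begin{theorem} \label{monic}
If $V \in \cR$ is not a square, then
\[ \# \{ G \in \cM_n : G^2+V \text{ is prime} \} = \frac{q^n}{2n} + O(q^{(1-\delta)n}). \]
\end{theorem}

In characteristic two, prescribing the derivative of a polynomial amounts to prescribing every second coefficient, and the possible derivatives are the squares. So the theorem can be read as a statement about primes with half of their coefficients fixed:

\begin{cor} \label{derivative}
Let $S \in \cR$ be a nonzero square. The number of primes $P$ of degree $2n$ with $P'=S$ is $q^n/(2n)+O(q^{(1-\delta)n})$.
\end{cor}

\begin{proof}
For large $n$, the elements of $\cM_{2n}$ with derivative $S$ are the polynomials $G^2+TS$ with $G \in \cM_n$.
\end{proof}

Primes with constant derivative are Thakur's \emph{special Wilson primes}. He met them in factoring the polynomials below~\cite[Theorem 7]{Thakur}.

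\begin{cor}
For $c \in \FF_q^{\times}$, the polynomial $\prod_{i=1}^{2n-1} (T^{q^i}-T) - c$ has $q^n/(2n)+O(q^{(1-\delta)n})$ distinct prime factors of degree $2n$.
\end{cor}

\begin{proof}
If $x$ is a root of a prime $P$ of degree $2n$, then the value of the product at $x$ is $P'(x)$. Since $\deg P'<2n$, this equals $c$ exactly when $P'=c$. Apply Corollary~\ref{derivative}.
\end{proof}

Next we allow a leading coefficient. Up to a scalar, an irreducible inseparable quadratic in $\cR[X]$ has the form
\begin{equation} \label{fdef}
\bff(X)=UX^2+V, \qquad U \text{ monic}, \quad \gcd(U,V)=1, \quad (UV)' \neq 0.
\end{equation}
It has no root modulo a prime dividing $U$, and exactly one root modulo any other prime. The singular series of Bateman and Horn~\cite{BH} is therefore
\[ \mathfrak{S} = \prod_{P \mid U} \left( 1-\frac{1}{|P|} \right)^{-1} . \]

\begin{theorem} \label{main}
For $\bff$ as in~\eqref{fdef}, we have
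\[ \sum_{G \in \cM_n} \Lambda(\bff(G)) = \mathfrak{S} q^n + O(q^{(1-\delta)n}). \]
The number of $G \in \cM_n$ with $\bff(G)$ prime is $\mathfrak{S} q^n/(2n+\deg U)+O(q^{(1-\delta)n})$.
\end{theorem}

Theorem~\ref{monic} is the case $U=1$.

\begin{remark}
We have not tried to optimize $\delta$. The proof does not apply to separable quadratics such as $X^2+X+T$, because Section~\ref{sec large} relies on the derivative of $U\bff(G)$ being independent of $G$.
\end{remark}

\subsection{History of the problem}
Over the integers, Landau's problem is open. Over $\FF_q[T]$, the direct translation of the Bateman--Horn conjecture can fail: Swan~\cite{Swan} observed that $X^8+T^3$ has no prime values on $\FF_2[T]$, although it has no local obstruction. Conrad, Conrad and Gross~\cite{CCG} traced such failures to a periodic bias of the M\"obius function on the values of inseparable polynomials, and proposed a corrected conjecture; see also~\cite{CC}. In characteristic two their periodicity theorem requires a polynomial in $X^4$, which leaves out all inseparable quadratics. Theorem~\ref{main} shows that these need no correction.

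Pollack~\cite{Pollack} produced infinitely many prime values for certain polynomials with constant coefficients, and Entin~\cite{Entin} proved asymptotic formulas as $q \to \infty$ with the degrees fixed. For fixed $q$, the closest earlier result is due to Sawin and Shusterman~\cite{SS2}. They proved the Bateman--Horn formula for monic quadratics when $q$ is a power of an odd prime $p$ and $q>2^{10}3^2e^2p^4$, following their theorem on twin primes~\cite{SS1}. Gou, Wang and Xu~\cite{GWX} have recently treated prime pairs for all odd $q>10^{200}$. To our knowledge, Theorem~\ref{main} gives the first Bateman--Horn asymptotic for a nonlinear polynomial in one variable over $\FF_2[T]$, or over any fixed field of characteristic two.

We take from~\cite{SS1,SS2} the division of the problem into three ranges, and the idea of studying $\mu$ on polynomials with a fixed derivative. Those papers then use \'etale cohomology, with Betti number bounds which force $q$ to be large. Our estimates are elementary, and so lose nothing when $q$ is small.

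\section{The M\"obius function, and residues} \label{sec mobius}

For $Z \in \wcK$, let $[Z]$ be the coefficient of $T^{-1}$ in $Z$. Put
\[ \psi(x)=(-1)^{\Tr_{\FF_q/\FF_2}(x)}, \qquad e(Z)=\psi([Z]). \]
The additive character $e$ is trivial on $\cR$, and on all $Z$ with $|Z|<1/q$. Since $\psi(x^2)=\psi(x)$ and $[TZ^2]=[Z]^2$, we have
\begin{equation} \label{cartier}
e(TZ^2)=e(Z).
\end{equation}
For a rational function $Z$ and a nonzero polynomial $M$, let $\Res_M Z$ be the sum of the residues of $Z\,dT$ at the distinct roots of $M$. By the residue theorem, $[Z]$ is the sum of the residues at all finite points.

Each $F \in \cR$ can be written uniquely as $F=A^2+TB^2$, and then $F'=B^2$. Thus $F$ is squarefree if and only if $\gcd(A,B)=1$. We attach to $F$ the polynomials
\[ C=AA'+TBB', \qquad N=A'^2+TB'^2, \qquad \Omega=T(CN+AA'BB'). \]

\begin{prop} \label{formula}
If $F=A^2+TB^2$ is squarefree of degree $m \geq 1$, then
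\[ \mu(F)=\epsilon_m \, \psi\!\left( \Res_F \frac{\Omega}{B^2F} \right), \]
where the sign $\epsilon_m$ depends only on $m$ and $q$.
\end{prop}

This is a variant of the residue formulas of~\cite{CCG,CC}. We start from Berlekamp's discriminant~\cite{Berlekamp}, used in a related setting by Carmon~\cite{Carmon}, and express it through the elementary symmetric polynomial $\be_2$. We then compute $\be_2=(\bp_1^2-\bp_2)/2$ from the power sums $\bp_1$, $\bp_2$ by lifting to characteristic zero before dividing. Lifting in order to compute $\mu$ goes back to Swan~\cite{Swan}, and the same division of power sums is used by Speyer~\cite{Speyer} to evaluate sums over primes.

\begin{proof}
Let $x_1,\ldots,x_m$ be the roots of $F$. For $i \neq j$ put $t_{ij}=x_i/(x_i+x_j)$, so that $t_{ij}+t_{ji}=1$. Set
\[ \sigma=\sum_{i<j} t_{ij}, \qquad \beta=\sigma^2+\sigma=\sum_{i<j} t_{ij}t_{ji} \in \FF_q. \]
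Then $\Tr(\beta)=\sigma^q+\sigma$ is the number of inversions, modulo $2$, in the Frobenius permutation of the roots. Hence $\mu(F)=(-1)^m\psi(\beta)$.

Put $v_i=\sum_{j \neq i} t_{ij}$, and note that $\sum v_i=\binom{m}{2}$. We evaluate $\be_2$ on the list of all the $t_{ij}$ in two ways. Grouping $t_{ij}$ with $t_{ji}$ gives $\beta+\binom{m(m-1)/2}{2}$. Grouping by the first index gives $\be_2(v)+\binom{m}{3}$, because $t_{ij}t_{ik}+t_{ji}t_{jk}+t_{ki}t_{kj}=1$. So $\beta$ and $\be_2(v)$ differ by an integer depending only on $m$.

The expansion $F(x_i+z)=B(x_i)^2z+N(x_i)z^2+\cdots$ shows that $v_i$ is the value of $TN/B^2$ at $x_i$. We have
\begin{equation} \label{Csquare}
C^2 \equiv TB^2N \bmod F,
\end{equation}
so $v_i=w_i^2$, where $w_i$ is the value of $C/B^2$ at $x_i$. Thus $\psi(\be_2(v))=\psi(\be_2(w))$, and it remains to find $\be_2(w)$.

Let $\cO$ be the ring of integers in the unramified extension of $\mathbb{Q}_2$ with residue field $\FF_q$. Lift $A$ and $B$ to $\cO[T]$ without changing their degrees, and define $F$, $C$, $x_i$ and $w_i$ by the same formulas as before. The $x_i$ are integral, and $B(x_i)$ and $F'(x_i)$ are units. Since $\bp_1(w)^2 \equiv \binom{m}{2} \bmod 2$, we have $\bp_1(w) \equiv \binom{m}{2} \bmod 2$, and so $\bp_1(w)^2 \equiv \binom{m}{2}^2 \bmod 4$.

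In $\cO[T]$ we have the identities
\[ F'=B^2+2C, \qquad C^2=A'^2F+2TAA'BB'+B^2(T^2B'^2-TA'^2). \]
They give
\begin{align*}
\bp_2(w) &= \Res_F \frac{C^2F'}{B^4F} = \Res_F \frac{C^2}{B^2F}+2\Res_F \frac{C^3}{B^4F} \\
&= \left[ \frac{T^2B'^2-TA'^2}{F} \right] + 2 \Res_F \left( \frac{TAA'BB'}{B^2F}+\frac{C^3}{B^4F} \right).
\end{align*}
Comparing leading coefficients, the bracket is $-a^2$ if $m=2a$, and is $b^2$ if $m=2b+1$. Now divide $\bp_1(w)^2-\bp_2(w)$ by $2$, reduce modulo $2$, and use~\eqref{Csquare}. We find that $\be_2(w)$ differs from $\Res_F \Omega/(B^2F)$ by an integer depending only on $m$.
\end{proof}

For example, take $q=2$, $B=1$ and $A=T^2+aT+b$. The sum of residues is $[TAA'^3/F]=a$. Indeed $T^4+T$ and $T^4+T+1$ have an odd number of prime factors, while $T^4+T^2+T$ and $T^4+T^2+T+1$ have an even number.

We will use the residue theorem to move from the roots of $F$ to the other poles. Observe that
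\begin{equation} \label{affine}
\Omega=A\,\Omega_1+T^2BB'N, \qquad \text{where } \Omega_1=TA'(N+BB'),
\end{equation}
and that $\Omega_1$ and $N$ depend only on $A'$ and $B$.

\begin{lem} \label{simple}
Let $x$ be a simple root of $B$ with $A(x) \neq 0$, and let $\Theta \in \cK$ be regular at $x$. The residue of $(\Omega+\Theta)/(B^2F)$ at $x$ is the value at $x$ of
\[ \frac{TN^2+AA'N+\Theta'}{(AB')^2}. \]
\end{lem}

\begin{proof}
At $x$, the function $B^2F/(T-x)^2$ has value $(AB')^2(x)$ and derivative $0$. So the residue is the value of $(\Omega'+\Theta')/(AB')^2$. Second derivatives vanish in $\cR$, so $C'=N+BB'$ and $N'=B'^2$. From these, $\Omega' \equiv TN^2+AA'N \bmod B$.
\end{proof}

\section{Proof of the asymptotic formula} \label{sec proof}

In this section we deduce Theorem~\ref{main} from two estimates, which are proved in Sections~\ref{sec middle} and~\ref{sec large}.

Let $J$ be the monic scalar multiple of $(UV)'$. The derivative of $U\bff(G)=(UG)^2+UV$ is $(UV)'$, so any prime whose square divides $\bff(G)$ divides $J$. The values $\bff(G)$, for $G \in \cM_n$, are distinct monic polynomials of degree $2n+\deg U$. Hence only $O(1)$ of them are proper prime powers, and the second assertion of the theorem follows from the first.

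We may also assume that all values of $\bff$ are squarefree. To see this, write $G=JG_1+G_0$ with $\deg G_0<\deg J$, so that $\bff(G)=UJ^2G_1^2+\bff(G_0)$. A class $G_0$ for which $\bff(G_0)$ has a prime factor in common with $J$ contributes $O(1)$. For any other class, $UJ^2X^2+\bff(G_0)$ satisfies~\eqref{fdef} and has only squarefree values. There are $|J|\prod_{P \mid J,\, P \nmid U}(1-|P|^{-1})$ such classes, each with main term $q^n|J|^{-1}\prod_{P \mid UJ}(1-|P|^{-1})^{-1}$. These add up to $\mathfrak{S}q^n$.

\textbf{For the rest of the paper, all values of $\bff$ are squarefree.} For $D$ squarefree and prime to $U$, let $G_D$ denote the unique root of $\bff$ modulo $D$. Here are the two estimates.

\begin{prop} \label{middle}
Uniformly for $H \in \cR$ with $\deg H \leq m/2$,
\[ \sum_{\substack{D \in \cM_m \\ \gcd(D,U)=1}} \mu(D)\, e\!\left( \frac{HG_D}{D} \right) \ll q^{119m/120}. \]
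\end{prop}

\begin{prop} \label{large}
Uniformly for $G_0 \in \cR$ and monic $E$ with $\deg E \leq 249n/250$,
\[ \sum_{\substack{G \in \cM_n \\ G \equiv G_0 \bmod E}} \mu(\bff(G)) \ll \frac{q^{(1-2\delta)n}}{|E|}. \]
\end{prop}

Since $\Lambda(F)=-\sum_{D \mid F}\mu(D)\deg D$, with $D$ monic, the sum in Theorem~\ref{main} is
\[ -\sum_{m=0}^{2n+\deg U} m s_m, \qquad \text{where } s_m=\sum_{D \in \cM_m}\mu(D)\,\#\{G \in \cM_n : D \mid \bff(G)\}. \]

If $m \leq n$, every class modulo $D$ contains $q^{n-m}$ elements of $\cM_n$. So $s_m=q^na_m$, where
\[ \sum_{m \geq 0} a_mz^m=\prod_{P \nmid U}\left(1-(z/q)^{\deg P}\right)=(1-z)\prod_{P \mid U}\left(1-(z/q)^{\deg P}\right)^{-1}. \]
This function is holomorphic for $|z|<q$, and its derivative at $1$ is $-\mathfrak{S}$. Therefore $a_m \ll q^{-m/2}$, and
\[ -\sum_{m \leq n} ms_m=\mathfrak{S}q^n+O(nq^{n/2}). \]

Suppose that $n<m \leq 241n/240$. The class $G_D$ contains at most one element of $\cM_n$. It contains one exactly when the coefficients of $T^{-1},\ldots,T^{n-m}$ in $(G_D+T^n)/D$ all vanish. By orthogonality of characters,
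\[ s_m=q^{n-m}\sum_{\deg H<m-n}\ \sum_{\substack{D \in \cM_m \\ \gcd(D,U)=1}}\mu(D)\,e\!\left(\frac{HG_D}{D}\right)e\!\left(\frac{HT^n}{D}\right), \]
where $H=0$ is included. The last factor does not depend on $D$, as $[HT^n/D]$ is the coefficient of $T^{m-n-1}$ in $H$. Proposition~\ref{middle} gives $s_m \ll q^{119m/120} \leq q^{239n/240}$.

Finally, suppose that $m>241n/240$. The cofactor $E=\bff(G)/D$ has degree $k=2n+\deg U-m \leq 249n/250$, and $\mu(D)=\mu(E)\mu(\bff(G))$. So
\[ s_m=\sum_{\substack{E \in \cM_k \\ \gcd(E,U)=1}}\mu(E)\sum_{\substack{G \in \cM_n \\ G \equiv G_E \bmod E}}\mu(\bff(G)) \ll q^{(1-2\delta)n} \]
by Proposition~\ref{large}. Adding the three ranges proves Theorem~\ref{main}. \qedsymbol

\medskip
Both remaining sections use the following notation. Write $U=U_0U_1^2$ with $U_0$ and $U_1$ monic and $U_0$ squarefree. Put $L=U_0U_1$, and write $U_0V=R^2+T\Delta^2$. Then $\Delta \neq 0$, and
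\begin{equation} \label{square}
U_0\,\bff(G)=(LG+R)^2+T\Delta^2.
\end{equation}

\section{Divisors just beyond the square root} \label{sec middle}

Here we prove Proposition~\ref{middle}, for which we may assume that $m$ is large. We will turn the sum into an incomplete Kloosterman sum, and estimate that by shifting the variable by products, as in Burgess~\cite{Burgess} and Friedlander and Iwaniec~\cite{FI}.

Let $D \in \cM_m$ be squarefree and prime to $U$. Write
\[ F=U_0D=A^2+TB^2, \qquad y=|F|^{1/2} \asymp q^{m/2}, \qquad \Theta=\frac{H^2U_0V}{U_1^2}. \]
Then $B \neq 0$ and $|A|,|B| \leq y$. At a root of $D$ we have $G_D^2=V/U$ and $U_0D'=B^2$. Squaring the argument of $\psi$, we get
\[ e\!\left(\frac{HG_D}{D}\right)=\psi\Bigg(\sum_{D(x)=0}\frac{H^2V}{UD'^2}(x)\Bigg)=\psi\!\left(\Res_D\frac{\Theta}{B^2F}\right). \]

Factor $B=B_1B_2$, where $B_1$ is the product of the primes which divide $B$ exactly once and do not divide $U$. The polynomials $D$, $UB_2$ and $B_1$ are pairwise coprime, and their roots include all finite poles of $(\Omega+\Theta)/(B^2F)$. Proposition~\ref{formula} and the residue theorem give
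\begin{equation} \label{moved}
\mu(D)\,e\!\left(\frac{HG_D}{D}\right)=\pm\,\gamma(A)\,\psi\!\left(\Res_{B_1}\frac{\Omega+\Theta}{B^2F}\right),
\end{equation}
where the sign does not depend on $D$, and
\[ \gamma(A)=e\!\left(\frac{\Omega+\Theta}{B^2F}\right)\psi\!\left(\Res_{U_0}\frac{\Omega}{B^2F}+\Res_{UB_2}\frac{\Omega+\Theta}{B^2F}\right). \]

Each $B$ contributes $O(y)$ to our sum, and we use this trivial bound unless
\begin{equation} \label{good}
|B| \geq y^{29/30} \qquad \text{and} \qquad |B_2| \leq y^{1/30}.
\end{equation}
Up to a scalar, $B_2$ is a divisor of $U$ times a square times a cube, so there are $O(q^{k/2})$ possibilities for $B_2$ of degree $k$. Hence only $O(y^{59/60})$ values of $B$ violate~\eqref{good}. It suffices to show that each other $B$ contributes $O(y^{59/60})$, for then the total is $O(y^{119/60})$, as required.

Fix $B$ satisfying~\eqref{good}, so that $|B_1| \geq y^{14/15}$. Call $A$ \emph{admissible} if $\gcd(A,B_2)=1$ and $A^2+TB^2$ is $U_0$ times an element of $\cM_m$ prime to $U$. The $D$ belonging to $B$ correspond to the admissible $A$ which are prime to $B_1$. The formula for $\gamma(A)$ makes sense for all admissible $A$.

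\begin{lem} \label{shift}
If $LB_2 \mid W$ and $|W| \ll y^{13/30}$, then $A \mapsto A+W^2$ permutes the admissible polynomials, and preserves $A'$ and $\gamma(A)$.
\end{lem}

\begin{proof}
The derivative $A'$ is unchanged, and $F$ becomes $\widetilde{F}=F+W^4$, so admissibility is preserved. By~\eqref{affine}, the function $(\Omega+\Theta)/(B^2F)$ changes by
\begin{equation} \label{change}
\frac{W^2\Omega_1}{B^2\widetilde{F}}+\frac{W^4(\Omega+\Theta)}{B^2F\widetilde{F}}.
\end{equation}
We have $|\Omega_1| \ll y^3$ and $|\Omega+\Theta| \ll y^4$. So~\eqref{change} has absolute value $O(y^{-1/15})$, and $e$ is trivial on it. At a root of $UB_2$, the polynomials $F$ and $\widetilde{F}$ vanish to the same order as $U_0$, and $B$ vanishes to the same order as $B_2$. Since $U_1^2\Theta \in \cR$ and $U_0U_1B_2 \mid W$, the function~\eqref{change} is regular there. The same holds with $\Theta$ omitted. So the residues in $\gamma(A)$ do not change.
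\end{proof}

The ring $\cR/B_1$ is a product of finite fields; let $\omega$ be the number of factors. Every element has a unique square root, and we put $\tau=\sqrt{T}$ and $\theta=\sqrt{\Theta'}$. Let $\Psi$ be the product of the characters $(-1)^{\Tr}$ of the factors, using absolute traces. Then $\Psi(z^2)=\Psi(z)$. By Lemma~\ref{simple}, and since $N=(A'+\tau B')^2$, the last factor of~\eqref{moved} is
\[ \Psi\!\left(\frac{\tau N+\theta}{AB'}+\frac{A'N}{AB'^2}\right)=\Psi\!\left(\frac{\bc(A')}{A}\right), \qquad \bc(X)=\frac{(X+\tau B')^3+\theta B'}{B'^2}. \]
All we need to know about $\bc$ is that it is a cubic, independent of $A$, whose leading coefficient is a unit. We agree that $\Psi(a/b)=0$ when $b$ is not a unit. Our task is then to bound
\[ \xi=\sum_{A \text{ admissible}}\gamma(A)\,\Psi\!\left(\frac{\bc(A')}{A}\right). \]

Let $\cP$ be the set of primes of degree $\lfloor \tfrac{3}{20}\log_q y \rfloor$ not dividing $B_1$, so that $\#\cP \gg y^{3/20}/m$. Let $\cS$ be the set of polynomials of degree less than $\lfloor \tfrac14 \log_q y \rfloor$, so that $\#\cS \asymp y^{1/4}$. Lemma~\ref{shift} applies to $W=LB_2PS$ for $P \in \cP$ and $S \in \cS$. Averaging over these shifts gives
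\begin{equation} \label{averaged}
|\xi| \leq \frac{1}{\#\cP\,\#\cS}\sum_{a,b \in \cR/B_1} r(a,b)\,|\phi(a,b)|, \qquad \phi(a,b)=\sum_{S \in \cS}\Psi\!\left(\frac{a}{b+S^2}\right).
\end{equation}
Here $r(a,b)$ counts the pairs $(A,P)$, with $|A| \leq y$ and $P \in \cP$, such that $a=\bc(A')/(LB_2P)^2$ and $b=A/(LB_2P)^2$. Clearly $\sum r(a,b) \ll y\,\#\cP$. In the next two lemmas we use the divisor bound $2^{\omega} \ll y^{\varepsilon}$.

\begin{lem} \label{energy}
We have $\sum_{a,b} r(a,b)^2 \ll y^{1+\varepsilon}\,\#\cP$.
\end{lem}

\begin{proof}
We must count the solutions of
\[ \bc(A_1')P_2^2 \equiv \bc(A_2')P_1^2, \qquad A_1P_2^2 \equiv A_2P_1^2 \pmod{B_1}. \]
Write $A_i=Y_i^2+TZ_i^2$, so that $A_i'=Z_i^2$ and $|Y_i|,|Z_i| \leq y^{1/2}$. Fix $P_1$, $P_2$ and $Z_1$. The first congruence leaves at most $3^{\omega}$ classes for $Z_2$ modulo $B_1$, and hence at most $3^{\omega}$ values of $Z_2$. Fix one. The square root of the second congruence determines $Y_1P_2+Y_2P_1$ modulo $B_1$. This polynomial has absolute value at most $y^{13/20}<|B_1|$, so it is determined exactly.

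If $P_1=P_2$, there are $O(y^{1/2})$ choices of $(Y_1,Y_2)$. If $P_1 \neq P_2$, then $Y_1$ is determined modulo $P_1$, so there are $O(y^{1/2}/|P_1|)=O(y^{1/2}/\#\cP)$ choices. Summing over $P_1$, $P_2$, $Z_1$ and $Z_2$ gives $O(3^{\omega}y\,\#\cP)$.
\end{proof}

\begin{lem} \label{moment}
We have $\sum_{a,b}\phi(a,b)^8 \ll y^{1+\varepsilon}(\#\cS)^8$.
\end{lem}

\begin{proof}
Expand the power and sum over $a$. The result is $|B_1|$ times the number of tuples $(S_1,\ldots,S_8,b)$ for which each $b+S_i^2$ is a unit and
\begin{equation} \label{eight}
\sum_{i=1}^8\frac{1}{b+S_i^2}=0.
\end{equation}
There are $O((\#\cS)^4)$ choices of $(S_1,\ldots,S_8)$ in which every value occurs an even number of times. They account for $O(y(\#\cS)^4)=O((\#\cS)^8)$ tuples.

Otherwise, after reordering, $S_1$ occurs an odd number of times. Consider a prime factor of $B_1$ which divides none of the nonzero $S_i+S_1$. Modulo this prime, the left side of~\eqref{eight} is a rational function of $b$ with a pole at $S_1^2$, so it has at most $7$ zeros. The number of $b$ is therefore at most
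\[ 7^{\omega}\prod_{i:\,S_i \neq S_1}|\gcd(S_i+S_1,B_1)|. \]
Summing over the monic divisors of $B_1$ shows that $\sum_{S \in \cS \setminus \{0\}}|\gcd(S,B_1)| \leq 2^{\omega}\#\cS$. So this case accounts for $O(y^{\varepsilon}(\#\cS)^8)$ tuples.
\end{proof}

H\"older's inequality bounds the sum in~\eqref{averaged} by $(\sum r)^{3/4}(\sum r^2)^{1/8}(\sum\phi^8)^{1/8}$. Using Lemmas~\ref{energy} and~\ref{moment}, we obtain
\[ |\xi| \ll y^{1+\varepsilon}(\#\cP)^{-1/8} \ll y^{1-3/160+2\varepsilon}. \]
Since $3/160>1/60$, this proves Proposition~\ref{middle}. \qedsymbol

\section{Large divisors} \label{sec large}

It remains to prove Proposition~\ref{large}. We will see that, on suitable small sets, $\mu(\bff(G))$ is given by the character $e$ applied to a reciprocal. Weyl differencing handles such sums, because the repeated differences of $1/X$ in characteristic two have a closed form. That closed form is a standard identity for additive polynomials, familiar from the theory of the Carlitz exponential~\cite{Goss}.

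\begin{lem} \label{weyl}
Let $d$ be large, and let $Z,\Gamma \in \wcK$ satisfy $\deg Z=d$ and $298d \leq \deg\Gamma \leq 301d$. Put
\[ j=\left\lfloor\frac{512d-\deg\Gamma}{1022}\right\rfloor, \qquad \text{so that } \frac{d}{5} \leq j \leq \frac{d}{4}-1. \]
Let $\cS$ be the set of polynomials of degree less than $j$. For every additive character $\chi$ of $\cS$,
\[ \frac{1}{\#\cS}\sum_{S \in \cS}\chi(S)\,e\!\left(\frac{T\Gamma^2}{Z+S^2}\right) \ll q^{-j/2^{20}}. \]
\end{lem}

\begin{proof}
Apply the Cauchy--Schwarz inequality ten times. The character $\chi$ disappears, and the $1024$th power of the left side is at most the average, over $S,S_1,\ldots,S_{10} \in \cS$, of
\begin{equation} \label{differenced}
e\!\left(T\Gamma^2\sum_H\frac{1}{Z+S^2+H^2}\right).
\end{equation}
Here $H$ runs over the $1024$ subset sums of $S_1,\ldots,S_{10}$, with multiplicity. Let $\Pi_i$ be the product of the $2^i-1$ sums of nonempty subsets of $S_1,\ldots,S_i$. The polynomial $\prod_H(X+H^2)$ is additive in $X$, so its derivative with respect to $X$ is the constant $\Pi_{10}^2$. Taking its logarithmic derivative gives
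\[ \sum_H\frac{1}{X+H^2}=\frac{\Pi_{10}^2}{\prod_H(X+H^2)}. \]
At $X=Z+S^2$, the denominator is $Z^{1024}$ up to a relative error less than $q^{2j-d}$.

Put $\Upsilon=\Gamma/Z^{512}$. By the choice of $j$,
\begin{equation} \label{tuned}
1022j \leq -\deg\Upsilon<1022(j+1).
\end{equation}
In particular $|\Upsilon\Pi_{10}|<q^j$. So the argument of $e$ in~\eqref{differenced} differs from $T\Upsilon^2\Pi_{10}^2$ by less than $q^{1+4j-d}<1/q$. By~\eqref{cartier}, the expression~\eqref{differenced} equals $e(\Upsilon\Pi_{10})$.

We have $\Pi_{10}=\Pi_9\prod_K(S_{10}+K)$, where $K$ runs over the subset sums of $S_1,\ldots,S_9$. This is additive in $S_{10}$. Thus $e(\Upsilon\Pi_{10})$ is a character of $S_{10}$, and we will show that it is usually nontrivial.

Put $\ell=\lfloor j/1024\rfloor$. Outside a proportion at most $511q^{-\ell}$ of the tuples $(S_1,\ldots,S_9)$, all $511$ sums of nonempty subsets have degree at least $j-\ell$. For such a tuple,
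\[ 1022(j-\ell) \leq \deg\Pi_9^2 \leq 1022(j-1). \]
By~\eqref{tuned}, the integer $k=-1-\deg(\Upsilon\Pi_9^2)$ satisfies $0 \leq k<1022(\ell+1) \leq j-\ell$, since $d$ is large. Take $S_{10}=cT^k$ with $c \in \FF_q^{\times}$. Its degree is less than that of every nonzero $K$, so $\Upsilon\Pi_{10}$ has the same leading term as $cT^k\Upsilon\Pi_9^2$. That term has degree $-1$, and we can choose $c$ so that its coefficient has trace $1$. The character is therefore nontrivial, and its average over $S_{10}$ is zero.

So the average of~\eqref{differenced} is at most $511q^{-\ell}$. Take $1024$th roots.
\end{proof}

We now turn to the proposition. Put $A=LG+R$ and $F=A^2+T\Delta^2$. By~\eqref{square}, $F=U_0\bff(G)$. The two factors are squarefree and coprime, so $\mu(\bff(G))=\mu(U_0)\mu(F)$. Proposition~\ref{formula}, with $B=\Delta$, and the residue theorem give
\begin{equation} \label{atInfinity}
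\mu(\bff(G))=\pm\,e\!\left(\frac{\Omega}{\Delta^2F}\right)\psi\!\left(\Res_{\Delta}\frac{\Omega}{\Delta^2F}\right),
\end{equation}
with a sign that is the same for all $G \in \cM_n$. The last factor depends only on $A$ modulo $\Delta^2$, since this determines $A'$, $\Omega$ and $F$ modulo $\Delta^2$.

We can write $\Omega=TAA'^3+\Omega^{*}$, where $\Omega^{*}$ is a fixed polynomial over $\cR$ of degree at most $2$ in $A$ and $A'$. Then
\begin{equation} \label{split}
\frac{\Omega}{\Delta^2F}=\frac{TA'^3}{\Delta^2A}+\frac{T^2A'^3+A\,\Omega^{*}/\Delta^2}{AF}.
\end{equation}
The last fraction has a numerator of degree at most $3$ in $A$ and $A'$, and a denominator of absolute value $|A|^3$. So replacing $A$ by $A+W$, with $|W|<|A|$, changes it by $O(|W|/|A|)$.

Put $d=\lfloor n/300\rfloor$. Since $\deg E \leq 249n/250$, we can choose a multiple $M$ of $EL\Delta^2$ with $\deg M=n+\deg L-d$. Put $Z=A/M$, which has degree $d$. The set of $A$ arising in Proposition~\ref{large} is stable under $A \mapsto A+MK$ for $K \in \cR$ with $\deg K<d$, that is, under $Z \mapsto Z+K$.

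If $\deg Z'<0$, then the coefficients of $T,T^3,T^5,\ldots$ in $Z$ all vanish. This happens for a proportion at most $q^{-\lfloor d/2\rfloor}$ of the $A$, and we discard these. For the others, write $Z'=Y^2$ with $Y \in \cK$, and put
\[ \Gamma=MY^3/\Delta. \]
Then $0 \leq \deg Y \leq d/2$ and $\deg M=299d+O(1)$, so $298d \leq \deg\Gamma \leq 301d$. Let $j$ and $\cS$ be as in Lemma~\ref{weyl}. Adding a square to $Z$ does not alter $Z'$, and so does not alter $\Gamma$, $j$ or $\cS$. The remaining $A$ are therefore partitioned into sets of the form
\[ \{A+MS^2 : S \in \cS\}. \]

On such a set, the last factor of~\eqref{atInfinity} is constant. The last fraction in~\eqref{split} varies by $O(q^{-d/2})$, so its value under $e$ is constant too. Since $A'=M'Z+MZ'$, the first fraction in~\eqref{split} is
\[ \frac{T(M'Z+MZ')^3}{\Delta^2MZ}=\frac{T\Gamma^2}{Z}+C_0+C_1Z+C_2Z^2, \]
where $C_0$, $C_1$ and $C_2$ depend only on $M$, $\Delta$ and $Z'$. When $Z$ is replaced by $Z+S^2$, the last three terms change by $C_1S^2+C_2S^4$, which is additive in $S$. Hence, on our set,
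\[ \mu(\bff(G))=\pm\,\chi(S)\,e\!\left(\frac{T\Gamma^2}{Z+S^2}\right) \]
for a fixed sign and a fixed additive character $\chi$.

By Lemma~\ref{weyl}, the average of $\mu(\bff(G))$ over each of these sets is $O(q^{-j/2^{20}})$. We have $j \geq n/1500-1$ and $1/(1500 \cdot 2^{20})>2\delta$, so this is $O(q^{-2\delta n})$. The discarded proportion is smaller still, and there are $q^n/|E|$ terms in all. This proves Proposition~\ref{large}, and completes the proof of Theorem~\ref{main}. \qedsymbol

\end{document}
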